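\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\dist}{\mathsf{dist}}
\DeclareMathOperator{\Hdist}{\mathsf{hdist}}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calN}{\mathcal{N}}

\begin{document}

\title[Rigid simple groups and torsion groups]{Quasi-isometrically rigid simple groups and torsion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call an infinite finitely generated group $G$ \emph{qi-complete} if each self-quasi-isometry is uniformly close to a unique left translation. The left cosets of every subgroup of such a group are then reflected in every group quasi-isometric to $G$.

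We prove that every countable group embeds in a simple qi-complete group, and that there are continuum many qi-complete simple torsion groups. Qi-completeness is in fact generic, in the sense of Baire, among limits of non-elementary hyperbolic groups without finite normal subgroups.

We also embed every finitely presented group in a finitely presented qi-complete group, and every infinite finitely generated group as a qi-characteristic subgroup. Such subgroups can be distorted, which answers a question of Mart\'inez-Pedroza and S\'anchez Salda\~na.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with word metric $\dist$. Write $|g|=\dist(1,g)$, and let $\Hdist$ be the Hausdorff distance. Mart\'inez-Pedroza and S\'anchez Salda\~na~\cite{MS} ask when a subgroup $P\leq G$ has a counterpart in each group $H$ quasi-isometric to $G$, that is, subgroups of $H$ whose left cosets follow those of $P$. They show that it does if $P$ lies in a \emph{qi-characteristic} collection. This is a finite collection of subgroups, each of finite index in its commensurator, whose left cosets are permuted by all self-quasi-isometries up to an error depending only on the constants. We study groups in which the answer is positive for all subgroups at once.

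An infinite finitely generated group $G$ is \emph{qi-complete} if
\begin{enumerate}
\item every non-trivial conjugacy class of $G$ is infinite, and
\item for each $L$ there is $D$ such that every $L$-quasi-isometry $G\to G$ is at distance at most $D$ from a left translation.
\end{enumerate}
Such a group is its own quasi-isometry group. Every quasi-isometry $H\to G$ from a finitely generated group is close to a homomorphism, and $\{P\}$ is qi-characteristic whenever $P$ has finite index in its commensurator; see \cref{prop:consequences}.

Rigidity of this strength has been found in groups and spaces with special geometry.
\begin{itemize}
\item It holds for maximal non-arithmetic non-uniform lattices in $\Isom(\HH^n)$, $n\geq3$, by Schwartz~\cite{Sch95}, and for most extended mapping class groups~\cite{BKMM}. Kapovich and Kleiner~\cite{KK} built a hyperbolic group of finite index in the homeomorphism group of its boundary.
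\item Mosher, Sageev and Whyte~\cite{MSW} and Biswas~\cite{Bis} proved rigidity theorems for graphs of closed hyperbolic manifold groups. Margolis, Shepherd, Stark and Woodhouse~\cite{MSSW} showed that certain amalgams of this kind are commensurable to all groups quasi-isometric to them.
\item Heim, MacManus and Mineh~\cite{HMM} realised every countable group as the quasi-isometry group of a proper geodesic space, using graphs of rigid symmetric spaces.
\end{itemize}
Our main result shows that qi-completeness puts no restriction on subgroups, even for simple groups.

\begin{theorem}\label{thm:simple}
Every countable group embeds in a simple qi-complete group.
\end{theorem}

It is proved by a Baire category argument in the compact space $\mathcal G_k$ of groups marked by $k\geq2$ generators. Following~\cite{Osi21}, let $\mathcal H_0\subset\mathcal G_k$ consist of the non-elementary hyperbolic groups without non-trivial finite normal subgroups, and let $\mathcal H_{tf}\subset\mathcal H_0$ consist of the torsion-free ones. Generic properties of limits of hyperbolic groups have been studied since Champetier~\cite{Cha}. Minasyan, Osin and Witzel~\cite{MOW} used this setting to find continuum many quasi-isometry classes of various exotic groups. Here we determine the quasi-isometry class of a generic group.

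\begin{theorem}[\cref{thm:baire}]\label{thm:generic}
The qi-complete groups form a dense $G_\delta$ subset of $\overline{\mathcal H_0}$, and also of $\overline{\mathcal H_{tf}}$.
\end{theorem}

\begin{corollary}\label{cor:torsion}
There are continuum many pairwise non-quasi-isometric infinite simple torsion groups $G$ that are qi-complete. A finitely generated group is quasi-isometric to such a $G$ if and only if it maps onto $G$ with finite kernel. In particular it is a torsion group.
\end{corollary}

We do not know whether being a torsion group is a quasi-isometry invariant in general. Without simplicity we can control the embedding.

\begin{theorem}\label{thm:embedding}
Let $P$ be a finitely generated group. Then $P$ is an undistorted subgroup of a qi-complete group $\Gamma$, and any one of the following can be arranged.
\begin{enumerate}
\item If $P$ is finitely presented, then $\Gamma$ is finitely presented.
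\item If $P$ is hyperbolic, then $\Gamma$ is hyperbolic.
\item If $P$ is infinite, then $\{P\}$ is qi-characteristic in $\Gamma$.
\end{enumerate}
\end{theorem}

The same construction gives a finitely presented group with an exponentially distorted, finitely presented, qi-characteristic subgroup (\cref{ex:distorted}). This answers \cite[Question~2.17]{MS} in the negative.

All these results come from one criterion, \cref{thm:frame}. Suppose that $\Gamma$ is generated by two closed hyperbolic manifold groups $B_1,B_2$ that share a non-abelian free subgroup. If $B_i$ carries all the cohomology of $\Gamma$ in its own dimension, then quasi-isometries permute the cosets of $B_i$. They also preserve the pattern in which these cosets meet, so they are close to a translation on each coset. The shared free subgroup forces all these translations to agree. The criterion assumes no splitting of $\Gamma$, and it survives suitable Dehn fillings. This makes qi-complete groups dense, and a compactness argument makes them generic.

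Several ingredients are due to others. Sliding a cohomology class along a subgroup is the idea behind the mobility sets of Kleiner and Margolis~\cite{Mar18}. Rigidity on each coset is the pattern rigidity of Schwartz~\cite{Sch97} and Biswas~\cite{Bis}. The use of Dehn fillings to build quotients with controlled cohomology follows Petrosyan and Sun~\cite{PS}. Generic simplicity and torsion come from the methods of Olshanskii~\cite{Ols} and Osin~\cite{Osi10}.

\subsection*{Organization}
\cref{sec:complete} derives the consequences of qi-completeness and shows that it is a $G_\delta$ condition. \cref{sec:frames} proves the criterion. \cref{sec:amalgams} applies it to amalgams and proves \cref{thm:embedding}. \cref{sec:fillings} constructs qi-complete quotients. \cref{sec:generic} proves \cref{thm:simple}, \cref{thm:generic} and \cref{cor:torsion}.

\section{Qi-complete groups}\label{sec:complete}

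An \emph{$L$-quasi-isometry} is a map $f$ with $L$-dense image such that
\[L^{-1}\dist(x,y)-L\leq\dist(f(x),f(y))\leq L\dist(x,y)+L.\]
The closed $r$-neighborhood of $A$ is $\calN_r(A)$. A subgroup $K$ is \emph{malnormal} if $K\cap gKg^{-1}=1$ for all $g\notin K$. The identity
\begin{equation}\label{eq:conj}
\dist(ux,u'x)=|x^{-1}u^{-1}u'x|
\end{equation}
shows that distinct left translations of a qi-complete group are at infinite distance from each other.

\begin{proposition}\label{prop:consequences}
Let $G$ be qi-complete, let $H$ be finitely generated and let $q\colon H\to G$ be a quasi-isometry.
\begin{enumerate}
\item The map $q$ is at finite distance from a homomorphism $\rho\colon H\to G$ with finite kernel and image of finite index.
\item For every finite collection $\mathcal P$ of subgroups of $G$ there is a finite collection $\mathcal Q$ such that $q\colon(H,\mathcal Q)\to(G,\mathcal P)$ is a quasi-isometry of pairs. The numbers of filtered ends satisfy $\tilde e(H,\rho^{-1}(P))=\tilde e(G,P)$ for all $P\leq G$.
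\item If $P\leq G$ has finite index in its commensurator, then $\{P\}$ is qi-characteristic.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bar q$ be a quasi-inverse. The maps $x\mapsto q(h\bar q(x))$, $h\in H$, are quasi-isometries of $G$ with uniform constants. Each is uniformly close to the translation by a unique $\rho(h)\in G$, and uniqueness makes $\rho$ a homomorphism. Evaluating at $q(1)$ bounds $\dist(q(h),\rho(h))$. So $\rho$ is a quasi-isometry, which proves (1).

For (2), apply \cite[Proposition~2.13]{MS} to $\rho(H)\leq G$ and take preimages under $\rho$. The claim on filtered ends follows from \cite[Theorem~1.3]{MS}, since $\Hdist(q(\rho^{-1}(P)),P)<\infty$. Item (3) holds because left translations permute left cosets; compare \cite[Theorem~2.9]{MS}.
\end{proof}

Two points of $\mathcal G_k$ are close if their labelled Cayley graphs agree on a large ball.

\begin{proposition}\label{prop:Gdelta}
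The qi-complete groups form a $G_\delta$ subset of $\mathcal G_k$.
\end{proposition}

\begin{proof}
Being infinite is a closed condition. For a word $w$ and an integer $m$, the condition ``$w=1$ or $w$ has at least $m$ conjugates'' is open, so condition (1) of the definition is $G_\delta$. It remains to prove the following. If $G$ is qi-complete and $D$ is its constant for $L$, then for all $G'$ near $G$ every $L$-quasi-isometry of $G'$ is at distance at most $D$ from a left translation.

By condition (1), there is $R$ such that $w=1$ is the only element of $G$ with $|x^{-1}wx|\leq2D$ for all $|x|\leq R$. The same is then true in all $G'$ near $G$.

We claim that for $G'$ near $G$, every $L$-quasi-isometry $f$ of $G'$ and every $g\in G'$, there is $u_g\in G'$ with
\[\dist(f(x),u_gx)\leq D\quad\text{whenever }\dist(x,g)\leq R+1.\]
Otherwise there are $G_j\to G$ and counterexamples $f_j,g_j$. Composing with translations, assume $g_j=f_j(g_j)=1$. A subsequence of the $f_j$ converges pointwise to an $L$-quasi-isometry of $G$. The limit is within $D$ of a translation by some $u$ with $|u|\leq D$. Then $u$ also works for $f_j$ on the ball of radius $R+1$ for large $j$, a contradiction.

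Let $s$ be a generator and $w=g^{-1}u_g^{-1}u_{gs}g$. By \eqref{eq:conj}, $|x^{-1}wx|\leq2D$ for all $|x|\leq R$. Hence $u_g=u_{gs}$, and $u_g$ does not depend on $g$.
\end{proof}

\section{Frames}\label{sec:frames}

\subsection{Qi-characteristic subgroups from cohomology}

Let $\Gamma$ be finitely generated. Let $C^j(\Gamma)$ be the space of functions $c\colon\Gamma^{j+1}\to\Q$ whose support contains, for each $R$, only finitely many tuples of diameter at most $R$. Taking the coefficient of the identity identifies $\mathrm{Hom}_\Gamma(\Q[\Gamma^{j+1}],\Q\Gamma)$ with $C^j(\Gamma)$. So this complex computes $H^*(\Gamma;\Q\Gamma)$. It is the coarse cochain complex~\cite{Roe}: coarse embeddings induce pullbacks, and maps at finite distance induce the same map in cohomology. In particular quasi-isometries induce isomorphisms. A class can be evaluated on any cycle, possibly infinite, whose tuples have bounded diameter.

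Let $B\leq\Gamma$ be isomorphic to a torsion-free cocompact lattice in $\Isom^+(\HH^n)$. Lifting the fundamental class of $\HH^n/B$ gives a $B$-invariant $n$-cycle $z$ in $B$ with tuples of bounded diameter. Evaluation on $z$ is an isomorphism $H^n(B;\Q B)\to\Q$. Moreover
\begin{equation}\label{eq:PD}
H^j(B;M)=0\quad\text{for }j\neq n\text{ and every free $\Q B$-module }M.
\end{equation}
Call $B$ \emph{dominant} if the restriction $H^n(\Gamma;\Q\Gamma)\to H^n(B;\Q\Gamma)$ is an isomorphism. The cohomology of $B$ commutes with direct sums, and the components of this map are the restrictions of cochains to the left cosets of $B$. So dominance says that
\[H^n(\Gamma;\Q\Gamma)\longrightarrow\bigoplus_{gB\in\Gamma/B}\Q,\qquad\sigma\mapsto(\sigma(gz))_{gB},\]
is an isomorphism.

\begin{proposition}\label{prop:dominant}
Let $B\leq\Gamma$ be dominant. Distinct left cosets of $B$ are at infinite Hausdorff distance. For each $L$ there is $D$ such that every $L$-quasi-isometry $f$ of $\Gamma$ induces a permutation $f_B$ of $\Gamma/B$ with $\Hdist(f(gB),f_B(gB))\leq D$ for all $g$.
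\end{proposition}

\begin{proof}
Let $\{\sigma_{gB}\}$ be the basis of $H^n(\Gamma;\Q\Gamma)$ dual to the cosets. Suppose $g'B\subseteq\calN_r(gB)$. Then the inclusion of $g'B$ is at finite distance from a coarse embedding into $gB$. So a class that restricts to zero on $gB$ restricts to zero on $g'B$. Applying this to $\sigma_{g'B}$ gives
\begin{equation}\label{eq:nonested}
g'B\subseteq\calN_r(gB)\ \Longrightarrow\ g'B=gB.
\end{equation}

Fix a cocycle $c$ representing $\sigma_B$. For every $x\in\Gamma$ the translate $xc$ represents $\sigma_{xB}$. The cycle $f_*(gz)$ consists of tuples in $f(gB)$ of diameter at most some $R=R(L)$. Choose $D_0$ so that all tuples of diameter at most $R$ in the support of $c$ lie in $\calN_{D_0}(1)$.

Since $f^*$ is onto, some class is non-zero on $f_*(gz)$. Hence some basis element $\sigma_{g'B}$ is. For each $x\in g'B$, the cocycle $xc$ is therefore non-zero on a tuple of $f_*(gz)$. This gives
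\[g'B\subseteq\calN_{D_0}(f(gB)).\]
The same argument for a quasi-inverse $\bar f$ gives a coset $g''B\subseteq\calN_{D_1}(\bar f(g'B))$, with $D_1=D_1(L)$. Then $g''B$ lies in a neighborhood of $gB$, so $g''B=gB$ by \eqref{eq:nonested}. Applying $f$ shows that $f(gB)$ lies in a uniform neighborhood of $g'B$. Put $f_B(gB)=g'B$. The corresponding map for $\bar f$ is its inverse.
\end{proof}

\subsection{Blocks}

\begin{definition}
A \emph{block} of dimension $n\geq3$ is a pair $(B,C)$ as follows. The group $B$ is a torsion-free cocompact lattice in $\Isom^+(\HH^n)$, and $C\leq B$ is a malnormal quasiconvex free subgroup of rank two, with limit set $\Lambda C$. We require that every quasi-isometry of $B$ whose boundary map permutes the sets $b\Lambda C$, $b\in B$, is at finite distance from a left translation.
\end{definition}

This distance is then bounded in terms of the quasi-isometry constants, as it is for any two quasi-isometries of $\HH^n$ with the same boundary map.

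We use the following case of pattern rigidity~\cite{Bis}. Let $B<\Isom(\HH^n)$ be a cocompact lattice, $n\geq3$, and let $C\leq B$ be an infinite quasiconvex subgroup of infinite index. Then every quasiconformal homeomorphism of $\partial\HH^n$ that permutes the sets $b\Lambda C$ is conformal.

\begin{lemma}\label{lem:blocks}
For all $n\geq3$ and $r\geq2$ there are a lattice $B<\Isom^+(\HH^n)$ and a malnormal quasiconvex free subgroup $F\leq B$ of rank $r$ such that $(B,C)$ is a block for every rank two free factor $C$ of $F$.
\end{lemma}

\begin{proof}
Take a non-arithmetic cocompact lattice in $\Isom(\HH^n)$~\cite{GPS}. Its commensurator $\hat B$ is again a cocompact lattice~\cite{Mar91}. Let $B\leq\hat B$ be torsion-free, orientation-preserving and of finite index.

The hyperbolic group $\hat B$ has no non-trivial finite normal subgroup, so it has a malnormal quasiconvex non-abelian free subgroup $F'$ \cite[Theorem~2.24]{DGO}. The group $F'\cap B$ contains a rank two subgroup that is malnormal in $F'$ \cite[Theorem~C]{Kap}, and this contains a malnormal subgroup $F$ of rank $r$. Then $F$, and each free factor $C$ of $F$, is malnormal and quasiconvex in $\hat B$.

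Let $\Phi$ be the group of isometries of $\HH^n$ that permute the sets $b\Lambda C$, $b\in B$. By pattern rigidity it suffices to show $\Phi=B$. The family of these sets is discrete, so $\Phi$ is closed and its identity component preserves $\Lambda C$. This component is normalised by $B$ and is not $\Isom^+(\HH^n)$, so it is trivial by Borel density. Thus $\Phi$ is a lattice containing $B$, and $\Phi\leq\hat B$. The stabiliser of $\Lambda C$ in $\hat B$ commensurates $C$, so it equals $C$. Hence $\Phi=BC=B$.
\end{proof}

\subsection{The criterion}

\begin{definition}
A \emph{frame} of $\Gamma$ is a pair of subgroups $B_1,B_2$, with intersection $C$, such that:
\begin{enumerate}
\item[(F1)] $B_1$ and $B_2$ generate $\Gamma$, and $(B_1,C)$ and $(B_2,C)$ are blocks;
\item[(F2)] if $B_1\cap gB_2g^{-1}\neq1$, then $g\in B_1B_2$;
\item[(F3)] $B_1$ and $B_2$ are dominant.
\end{enumerate}
\end{definition}

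Condition (F2) is symmetric in $B_1$ and $B_2$. We will use that for subgroups $A,A'$ of a group with a proper left-invariant metric, each set $A\cap\calN_r(A')$ lies in a bounded neighborhood of $A\cap A'$ \cite[Lemma~2.2]{MSW}.

\begin{theorem}\label{thm:frame}
A group with a frame is qi-complete.
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{eq:FC}
\text{if $\{x^{-1}ux\colon x\in C\}$ is finite, then $u=1$.}
\end{equation}
Such a $u$ centralises a finite index subgroup $C'\leq C$. Then $C'\leq B_1\cap uB_2u^{-1}$, so $u=b_1b_2$ with $b_i\in B_i$. Now $b_1^{-1}C'b_1=b_2C'b_2^{-1}$ lies in $B_1\cap B_2=C$. Malnormality gives $b_1,b_2\in C$. So $u$ is an element of the free group $C$ centralising $C'$, and $u=1$. In particular all non-trivial conjugacy classes of $\Gamma$ are infinite.

Let $f$ be an $L$-quasi-isometry. We claim that there is $D=D(L)$ such that for each $g\in\Gamma$ and $i=1,2$ there is $u_i(g)\in\Gamma$ with
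\begin{equation}\label{eq:local}
\dist(f(x),u_i(g)x)\leq D\quad\text{for all }x\in gB_i.
\end{equation}
By symmetry let $i=1$. By \cref{prop:dominant}, after composing with translations we may assume that $g=1$ and $f_{B_1}(B_1)=B_1$. Then $f|_{B_1}$ is uniformly close to a map $\phi\colon B_1\to B_1$. A quasi-inverse of $f$ likewise gives a map $\bar\phi$. Bounded subsets of $\Gamma$ are finite, so $\phi$ and $\bar\phi$ are mutually quasi-inverse quasi-isometries for the word metric of $B_1$, with constants depending only on $L$.

Let $b\in B_1$ and write $f_{B_2}(bB_2)=g'B_2$. Since $bC=B_1\cap bB_2$, the infinite set $\phi(bC)$ lies in a neighborhood of $B_1\cap g'B_2g'^{-1}$. This subgroup is therefore non-trivial. By (F2), $g'\in b'B_2$ for some $b'\in B_1$, and the subgroup is $b'Cb'^{-1}$. Hence the boundary map of $\phi$ sends $b\Lambda C$ into $b'\Lambda C$. The same holds for $\bar\phi$. Distinct translates of $\Lambda C$ are disjoint, by malnormality, so the boundary map permutes them. As $(B_1,C)$ is a block, $\phi$ is uniformly close to a left translation. This proves the claim.

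By \eqref{eq:conj} and \eqref{eq:FC}, two left translations that are at finite distance on a coset of $C$ are equal. So $u_i(g)$ is determined by \eqref{eq:local} and depends only on $gB_i$. Also $u_1(g)=u_2(g)$, because $gC\subseteq gB_1\cap gB_2$. The function $u_1=u_2$ is thus invariant under right multiplication by $B_1$ and $B_2$. By (F1) it is constant, and $f$ is at distance at most $D$ from a left translation.
\end{proof}

\section{Qi-complete amalgams, and examples}\label{sec:amalgams}

We need two facts on relative hyperbolicity.
\begin{itemize}
\item Suppose $G$ is hyperbolic relative to $\mathcal P\cup\{F\}$ and $F$ embeds in a finitely generated group $A$. Then $G*_FA$ is hyperbolic relative to $\mathcal P\cup\{A\}$ \cite[Theorem~0.1(2)]{Dah}.
\item A peripheral subgroup that is itself relatively hyperbolic can be replaced by its own peripheral subgroups \cite[Corollary~1.14]{DS}. In particular hyperbolic peripheral subgroups can be omitted.
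\end{itemize}

Let $K$ be a non-trivial group generated by distinct non-trivial elements $s_1,\dots,s_m$, and let $n_1,n_2\geq3$ be distinct. Let $T_1$ be free on $t_1,\dots,t_m$ and let $C$ be free of rank two. Put
\[E=K*T_1*C,\qquad T_2=\langle s_1t_1,\dots,s_mt_m\rangle,\qquad F_i=\langle T_i,C\rangle.\]
The assignment $t_j\mapsto s_jt_j$ defines an automorphism of $E$ fixing $K$ and $C$. Hence $F_i=T_i*C$ is free of rank $m+2$, and $E=K*F_1=K*F_2$. Embed $F_i$ in a lattice $B_i$ of dimension $n_i$ as in \cref{lem:blocks}, and define
\[\Gamma(K)=B_1*_{F_1}E*_{F_2}B_2 .\]
This group is finitely presented if $K$ is. Let $v$ be the vertex of its Bass--Serre tree with stabiliser $E$.

\begin{proposition}\label{prop:amalgam}
The group $\Gamma=\Gamma(K)$ has the following properties.
\begin{enumerate}
\item The pair $B_1,B_2$ satisfies (F1) and (F2).
\item A non-trivial element of $K$ fixes no point of the tree other than $v$. The subgroup $K$ is malnormal and meets all conjugates of $B_1$ and $B_2$ trivially.
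\item $\Gamma$ is hyperbolic relative to $K$, and $K,B_1,B_2$ are undistorted.
\item For $n\geq3$ and every $\Gamma$-module $M$, restriction gives an isomorphism
\[H^n(\Gamma;M)\cong H^n(B_1;M)\oplus H^n(B_2;M)\oplus H^n(K;M).\]
\end{enumerate}
In particular, if $H^{n_i}(K;M)=0$ for $i=1,2$ and all free $\Q K$-modules $M$, then $\Gamma$ is qi-complete.
\end{proposition}

\begin{proof}
(1) The groups $F_1$ and $F_2$ generate $E$, so $B_1$ and $B_2$ generate $\Gamma$.

No non-trivial element of $T_2$ is conjugate into $T_1$ in $A=K*T_1$. To see this, write a cyclically reduced word in the $s_jt_j$ as a cyclic word in the $t_j^{\pm1}$ with coefficients in $K$. The coefficient between $t_i^{\epsilon}$ and $t_j^{\eta}$ is
\[s_j,\qquad 1,\qquad s_i^{-1}s_j,\qquad s_i^{-1}\]
for $(\epsilon,\eta)=(+,+),(+,-),(-,+),(-,-)$ respectively. In the two middle cases $i\neq j$. So nothing cancels. Not all consecutive signs are $(+,-)$, so a non-trivial coefficient occurs, as required.

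In particular $T_1\cap T_2=1$. Normal forms in $E=A*C$ give $F_1\cap F_2=C$, and hence $B_1\cap B_2=C$.

Next let $e\in E$ and $1\neq x\in F_1\cap eF_2e^{-1}$. We show that $e\in F_1F_2$. Changing $e$ within $F_1eF_2$, assume that $x\in T_1*C$ and $e^{-1}xe\in T_2*C$ are cyclically reduced. If they had at least two syllables, they would be cyclic permutations of each other and would share a syllable in $T_1\cap T_2$. They cannot lie in $T_1$ and $T_2$, by the above. So both lie in $C$, and $e\in C$.

Finally let $1\neq x\in B_1\cap gB_2g^{-1}$. Since $F_i$ is malnormal in $B_i$, the element $x$ fixes at most one edge at any vertex of type $B_i$. So the fixed geodesic between the vertices $B_1$ and $gB_2$ has length two. This means $g=b_1eb_2$ with $b_i\in B_i$, $e\in E$ and $b_1^{-1}xb_1\in F_1\cap eF_2e^{-1}$. Thus $g\in B_1B_2$.

(2) Since $E=K*F_i$, the subgroup $K$ is malnormal in $E$ and meets the $E$-conjugates of $F_i$ trivially. The statements follow.

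(3) The group $B_i$ is hyperbolic relative to $F_i$, and $E$ is hyperbolic relative to $K$. By the two facts above, $\Gamma$ is hyperbolic relative to $E$, and hence relative to $K$. Peripheral subgroups are undistorted, and so are the retracts $F_1,F_2$ of $E$. In a graph of groups whose edge groups are undistorted in the whole group, so are the vertex groups: each excursion of a path out of a vertex space can be replaced by a path of comparable length in an edge space.

(4) This is the Mayer--Vietoris sequence, since the edge groups are free and $E=K*F_1$.

For the last statement, take $M=\Q\Gamma$ and $n=n_i$ in (4). By \eqref{eq:PD} only the summand of $B_i$ survives. So (F3) holds, and \cref{thm:frame} applies.
\end{proof}

Say that a group $K$ has \emph{property (V)} if there is $d$ such that $H^n(K;M)=0$ for all $n>d$ and all free $\Q K$-modules $M$. Groups of finite rational cohomological dimension, including hyperbolic groups, have (V).

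\begin{lemma}\label{lem:vanishing}
Let $P$ be a group and let $M$ denote a free module over the relevant rational group ring. Then $H^n(P\times\Z^5;M)=0$ for $n\leq4$. If $P$ is infinite, then $H^n(\Z\wr P;M)=0$ for all $n$.
\end{lemma}

\begin{proof}
We have $H^n(\Z^m;M)=0$ for $n<m$. By the Lyndon--Hochschild--Serre spectral sequence, this passes to any group in which $\Z^m$ is subnormal. In $\Z\wr P$ this applies for every $m$.
\end{proof}

\begin{proof}[Proof of \cref{thm:embedding}]
We may assume $P\neq1$. For (1), take $\Gamma(P\times\Z^5)$ with $(n_1,n_2)=(3,4)$. For (2), take $\Gamma(P)$ with $n_1,n_2$ large; a group hyperbolic relative to a hyperbolic subgroup is hyperbolic. For (3), take $\Gamma(\Z\wr P)$. These groups are qi-complete by \cref{prop:amalgam} and \cref{lem:vanishing}. In each case $P$ is a retract of the undistorted subgroup $K$.

In case (3), a non-trivial element of the base of $\Z\wr P$ has finite stabiliser in $P$, so $P$ is its own commensurator in $K$. As $K$ is malnormal, $P$ is its own commensurator in $\Gamma$. Apply \cref{prop:consequences}(3).
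\end{proof}

\begin{example}\label{ex:distorted}
Let $K=\mathrm{SL}_3(\Z)$, and let $P\cong\Z^2\rtimes\mathrm{GL}_2(\Z)$ be the stabiliser of the line $\Q e_1$. A finite index subgroup of $P$ contains powers of the elementary matrices $E_{12}$ and $E_{13}$, so it preserves no other line. Hence $P$ is its own commensurator in $K$.

The element $E_{23}^j$ has length $O(\log j)$ in $K$. Its length in $P$ is linear in $j$, because $P$ maps onto the virtually free group $\mathrm{GL}_2(\Z)$. For large $n_1,n_2$ the group $\Gamma(K)$ is finitely presented and qi-complete. In it, $\{P\}$ is qi-characteristic and $P$ is exponentially distorted.
\end{example}

\section{Qi-complete quotients}\label{sec:fillings}

Let $P$ be a finitely generated group, possibly trivial. Call a finitely generated group $G\geq P$ \emph{$P$-admissible} if it is hyperbolic relative to $P$, differs from $P$, is not virtually cyclic, and has no non-trivial finite normal subgroup. When $P=1$ we omit it from peripheral structures, and the admissible groups are those of $\mathcal H_0$.

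\begin{theorem}\label{thm:quotient}
Let $P$ have property (V), let $G$ be $P$-admissible and let $\Omega\subset G$ be finite. Then $G$ has a $P$-admissible qi-complete quotient, by a map that is injective on $P$ and on $\Omega$. If $P=1$ and $G$ is torsion-free, the quotient can be chosen torsion-free.
\end{theorem}

We recall the results on Dehn filling that are used. Let $\Gamma'$ be finitely generated and hyperbolic relative to $\{P,W_1,W_2\}$. Given $N_i\trianglelefteq W_i$, let $\bar\Gamma$ be the quotient of $\Gamma'$ by the normal closure of $N_1\cup N_2$. Let $X$ and $\bar X$ be the cusped spaces~\cite{GM} of $\Gamma'$ and $\bar\Gamma$; they are locally finite graphs containing the Cayley graphs. A statement holds for \emph{deep} fillings if it holds whenever the $N_i$ avoid a certain finite set of non-trivial elements. For deep fillings:
\begin{enumerate}
\item[(D1)] The groups $P$ and $W_i/N_i$ embed in $\bar\Gamma$, and $\bar\Gamma$ is hyperbolic relative to them. The quotient map is injective on any finite set given in advance \cite[Theorem~1.1]{Osi07}. Consequently, for any $R$ given in advance, $X\to\bar X$ preserves distances on the balls of radius $R$ centred at elements of $\Gamma'$.
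\item[(D2)] The space $\bar X$ is $\delta$-hyperbolic, with $\delta$ independent of the filling; see \cite[Proposition~2.3]{AGM} and \cite[Appendix]{Ago}.
\item[(D3)] For all $n$ and every $\bar\Gamma$-module $M$, the quotient map induces an isomorphism $H^n(\bar\Gamma,\{W_i/N_i\};M)\cong H^n(\Gamma',\{W_i\};M)$. This is algebraic excision \cite[Theorem~A(ii)]{PS}, in the version for families proved there.
\end{enumerate}

\begin{proof}[Proof of \cref{thm:quotient}]
The group $G$ acts on a finite-dimensional contractible simplicial complex with stabilisers finite or conjugate to $P$, and finite for simplices of positive dimension~\cite{MPP}. The equivariant spectral sequence and property (V) give $d\geq2$ such that
\begin{equation}\label{eq:Gvanish}
H^n(G;M)=0\quad\text{for $n>d$ and every $\Q G$-module $M$ that is free over $\Q P$.}
\end{equation}
Let $\Gamma=\Gamma(G)$ with $n_1,n_2>d$.

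Since $G$ is admissible, it is hyperbolic relative to $P$ together with a free subgroup of rank two \cite[Section~4]{AMO}. Take a malnormal subgroup $U_1*U_2$ of that free group, with each $U_i$ of rank two. Then $G$, and hence $\Gamma$, is hyperbolic relative to $\{P,U_1,U_2\}$.

Choose distinct elements $z_1,\dots,z_r$ of $(B_1\setminus F_1)\cup(B_2\setminus F_2)$ that generate $\Gamma$. Let $Y_1$ be free on $y_1,\dots,y_r$, and put
\[\Gamma'=\Gamma*Y_1,\qquad Y_2=\langle z_1y_1,\dots,z_ry_r\rangle,\qquad W_i=\langle U_i,Y_i\rangle.\]
Then $\Gamma'=\Gamma*Y_2$ as well, and $W_i=U_i*Y_i$ is free. The subgroups $B_1,B_2$ satisfy (F2) in $\Gamma'$, because $\Gamma$ is malnormal in $\Gamma'$.

\begin{step}\label{step:peripheral}
$\Gamma'$ is hyperbolic relative to $\{P,W_1,W_2\}$, and all conjugates of these subgroups meet $B_1$ and $B_2$ trivially.
\end{step}

Since $\Gamma'=\Gamma*_{U_i}W_i$, it is hyperbolic relative to $\{P,W_i\}$ for each $i$, and so relative to $P$. Thus $W_i$ is undistorted, hence relatively quasiconvex \cite[Theorem~1.5]{Hru}. A finite almost malnormal collection of relatively quasiconvex subgroups that includes $P$ is again a peripheral structure \cite[Theorem~1.1]{Yan}. So it suffices to show that no non-trivial element of $W_2$ is conjugate into $W_1$.

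Take a cyclically reduced element of $U_2*Y_2$. If it lies in $U_2$ and is conjugate into $W_1$, then it is conjugate into $U_1$ in $\Gamma$, so it is trivial. Otherwise write it as a cyclic word in the $y_j^{\pm1}$ with coefficients in $\Gamma$. The coefficient between $y_i^\epsilon$ and $y_j^\eta$ is
\[hz_j,\qquad h,\qquad z_i^{-1}hz_j,\qquad z_i^{-1}h\qquad(h\in U_2)\]
for $(\epsilon,\eta)=(+,+),(+,-),(-,+),(-,-)$ respectively. In the two middle cases, $h\neq1$ if $i=j$. So this word is cyclically reduced. If it is conjugate into $W_1$, all its coefficients lie in $U_1\leq G$.

Some pair of consecutive signs is not $(+,-)$. The coefficients $hz_j$ and $z_i^{-1}h$ do not lie in $G$, since no $z_j$ lies in $E$. So suppose $z_i^{-1}hz_j\in G$. In the Bass--Serre tree of $\Gamma$ we get $hz_jv=z_iv$. The geodesics from $v$ to $z_jv$ and to $z_iv$ each begin with one of the edges $[v,B_1]$ and $[v,B_2]$. As $h$ fixes $v$ and preserves types, they begin with the same edge $[v,B_l]$, and $h$ fixes it. By \cref{prop:amalgam}(2), $h=1$ and $z_i^{-1}z_j\in B_l\cap G=1$. Then $i=j$ and $h=1$, which was excluded.

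An element of $\Gamma$ that is conjugate into $W_i$ is conjugate into $U_i\leq G$ within $\Gamma$. So the second assertion follows from \cref{prop:amalgam}(2).

\begin{step}\label{step:onto}
There are arbitrarily deep fillings $\bar\Gamma$ onto which $G$ maps, with $W_i/N_i\cong U_i$.
\end{step}

Since $U_i$ is a non-abelian free group, each finite subset of $U_i*Y_i$ is mapped injectively by some retraction onto $U_i$~\cite{Bau}. Let $N_i$ be the kernel of such a retraction. In $\bar\Gamma$ the elements $y_j$ and $z_jy_j$ lie in the image of $G$, and hence so does $z_j$. So $G\to\bar\Gamma$ is onto.

From now on $\bar\Gamma$ is a deep filling of this form, and bars denote images. By (D1), $G\to\bar\Gamma$ is injective on $P$ and on $\Omega$. Moreover $\bar\Gamma$ is hyperbolic relative to $\{P,U_1,U_2\}$, and hence relative to the proper subgroup $P$.

\begin{step}\label{step:intersections}
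The groups $B_i$ embed in $\bar\Gamma$, and their images satisfy (F1) and (F2).
\end{step}

The group $B_i$ is undistorted in $\Gamma'$ and meets the conjugates of the peripheral subgroups trivially. So it is quasi-isometrically embedded in the relative Cayley graph, by \cite[Theorem~1.5]{Hru} and \cite[Theorem~4.19]{Osi06}, and therefore also in $X$.

By (D1), geodesics in the Cayley graph of $B_i$ map to local quasi-geodesics in $\bar X$, with fixed constants and at a scale as large as we wish. By (D2) they are global quasi-geodesics. So $B_i\to\bar X$ is a quasi-isometric embedding with constants independent of the deep filling. The kernel of $B_i\to\bar\Gamma$ then lies in a fixed finite set, and is trivial by (D1).

Choose $D$, independent of the filling, so that any two of these quasi-geodesics, or their translates, are at Hausdorff distance at most $D$ whenever they have the same endpoints in $\bar X\cup\partial\bar X$. Only finitely many $g\in\Gamma'$ satisfy $\dist_X(1,g)\leq D$. Choose an integer $\kappa$ such that, for each of them, the set
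\[Z_g=\{b\in B_1\colon\dist_X(b,gB_2)\leq D\}\]
lies within distance $\kappa$ of $B_1\cap gB_2g^{-1}$ in the word metric of $B_1$. For deep fillings and each such $g$,
\begin{equation}\label{eq:lift}
b\in B_1,\quad|b|_{B_1}\leq\kappa+1,\quad\dist_{\bar X}(\bar b,\bar g\bar B_2)\leq D\quad\Longrightarrow\quad b\in Z_g .
\end{equation}
Indeed, if $\bar g\bar b_2$ is within $D$ of $\bar b$, then $|b_2|_{B_2}$ is bounded independently of the filling, and (D1) applies.

To prove (F2), let $1\neq\bar x\in\bar B_1\cap\bar g\bar B_2\bar g^{-1}$. It has infinite order. Choose geodesic lines $p$ in $B_1$ and $p'$ in $B_2$ at finite Hausdorff distance from the cyclic groups generated by $\bar x$ and $\bar g^{-1}\bar x\bar g$. The lines $\bar p$ and $\bar g\bar p'$ have the same endpoints, so they are at Hausdorff distance at most $D$. Changing $\bar g$ within $\bar B_1\bar g\bar B_2$ and translating the lines, we may assume that $p(0)=1$ and $\dist_{\bar X}(1,\bar g)\leq D$. Lift $\bar g$ to $g$ with $\dist_X(1,g)\leq D$. By \eqref{eq:lift}, $p(\kappa+1)\in Z_g$. By the choice of $\kappa$, the group $B_1\cap gB_2g^{-1}$ is non-trivial. Hence $g\in B_1B_2$.

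Next we show $\bar B_1\cap\bar B_2=\bar C$. Let $x\in B_1$ with $\bar x\in\bar B_2$, and assume that $x$ is shortest in $Cx$. A geodesic $p$ in $B_1$ from $1$ to $x$ satisfies $\dist_{B_1}(p(j),C)=j$, and $\bar p$ lies within $D$ of $\bar B_2$. If $|x|_{B_1}>\kappa$, then \eqref{eq:lift} gives $p(\kappa+1)\in Z_1$, contrary to the choice of $\kappa$. So $|x|_{B_1}\leq\kappa$. Then $\bar x=\bar b_2$ for some $b_2\in B_2$ of length bounded independently of the filling. By (D1), $x=b_2\in C$.

Finally $\bar B_1$ and $\bar B_2$ generate $\bar\Gamma$, because $\Gamma$ maps onto $\bar\Gamma$.

\begin{step}
The images of $B_1$ and $B_2$ are dominant in $\bar\Gamma$.
\end{step}

The groups $W_i$ and $W_i/N_i$ are free. So (D3) and the long exact sequences of the pairs give $H^n(\bar\Gamma;M)\cong H^n(\Gamma';M)\cong H^n(\Gamma;M)$ for $n\geq3$ and every $\bar\Gamma$-module $M$. By \cref{prop:amalgam}(4), the natural map
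\begin{equation}\label{eq:splitting}
H^n(\bar\Gamma;M)\longrightarrow H^n(B_1;M)\oplus H^n(B_2;M)\oplus H^n(G;M)
\end{equation}
is an isomorphism. Take $M=\Q\bar\Gamma$ and $n=n_i$. This module is free over $\Q P$, $\Q B_1$ and $\Q B_2$, since these three groups embed. By \eqref{eq:PD} and \eqref{eq:Gvanish}, only the summand of $B_i$ survives.

\medskip
Thus $\bar\Gamma$ has a frame, and it is qi-complete by \cref{thm:frame}. In particular it has no non-trivial finite normal subgroup, so it is $P$-admissible. If $P=1$ and $G$ is torsion-free, then $G$ has finite cohomological dimension over $\Z$. By \eqref{eq:splitting} so does $\bar\Gamma$, which is therefore torsion-free.
\end{proof}

\section{Generic groups}\label{sec:generic}

Let $P$ be a group with property (V) and a fixed finite generating tuple, empty if $P=1$. Let $\mathcal R(P)\subset\mathcal G_k$ be the set of $P$-admissible groups whose marking begins with this tuple. Thus $\mathcal R(1)=\mathcal H_0$. Every group in the closure of $\mathcal R(P)$ is infinite and contains $P$.

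We use the following consequence of Osin's small cancellation theorem \cite[Theorem~2.4 and Lemma~5.1]{Osi10}. Let $G$ be $P$-admissible, let $N$ be a non-trivial normal subgroup and let $\Omega\subset G$ be finite. Then $N$ maps onto a $P$-admissible quotient of $G$, by a map that is injective on $P$ and on $\Omega$. The quotient is torsion-free if $G$ is. The theorem applies because $N$ is non-elementary, contains loxodromic elements and normalises no non-trivial finite subgroup, so it is suitable in Osin's sense \cite[Section~3]{AMO}.

\begin{theorem}\label{thm:baire}
Let $\mathcal X$ be $\mathcal R(P)$ or $\mathcal H_{tf}$. The qi-complete groups form a dense $G_\delta$ subset of $\overline{\mathcal X}$, and the simple groups are comeager in $\overline{\mathcal X}$. The torsion groups are comeager in $\overline{\mathcal H_0}$.
\end{theorem}

\begin{proof}
A quotient that is injective on a large ball is close in $\mathcal G_k$. So the first claim follows from \cref{thm:quotient} and \cref{prop:Gdelta}. The other two are of a familiar kind~\cite{Cha,MOW,Osi21}; we include the arguments.

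For a word $w$, the set of marked groups in which $w$ is trivial or normally generates the group is open. It is dense in $\overline{\mathcal X}$ by Osin's theorem, applied to the normal closure of $w$. The intersection of these sets consists of simple groups.

The set in which $w$ has finite order is also open. To see that it is dense in $\overline{\mathcal H_0}$, let $w$ have infinite order in $G\in\mathcal H_0$, and let $E(w)$ be its maximal elementary subgroup. Choose $U_1,U_2\leq G$ as in \cref{sec:fillings}. A basis element $a$ of one of them is not commensurable with $w$, and $G$ is hyperbolic relative to $\{E(w),\langle a\rangle\}$. Fill $E(w)$ along a deep normal subgroup $\langle w^m\rangle$. By \cite[Theorem~1.1]{Osi07}, the quotient is hyperbolic and close to $G$, and $\langle a\rangle$ is an almost malnormal infinite cyclic subgroup of it. This subgroup is proper, as the quotient is non-abelian, so the quotient is non-elementary. A finite normal subgroup is centralised by a power of $a$, so it lies in $\langle a\rangle$ and is trivial. Hence the quotient belongs to $\mathcal H_0$.
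\end{proof}

This contains \cref{thm:generic}.

\begin{proof}[Proof of \cref{thm:simple}]
A countable group embeds in an infinite finitely generated group $P_0$. The group $P=\Z\wr P_0$ has property (V) by \cref{lem:vanishing}. The free product $P*\Z$ is $P$-admissible, so $\mathcal R(P)$ is non-empty for suitable $k$. By \cref{thm:baire} and Baire's theorem, its closure contains a simple qi-complete group. This group contains $P$.
\end{proof}

\begin{proof}[Proof of \cref{cor:torsion}]
By \cref{thm:baire}, the simple qi-complete torsion groups are comeager in $\overline{\mathcal H_0}$. An isolated point of this space would be both a non-elementary hyperbolic group and a torsion group, so there is none. Hence a comeager subset has the cardinality of the continuum. Isomorphism classes in $\mathcal G_k$ are countable. Quasi-isometric qi-complete groups are isomorphic, since each is its own quasi-isometry group. This gives continuum many quasi-isometry classes.

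An infinite simple group has no proper subgroup of finite index. So for such a $G$ the homomorphism of \cref{prop:consequences}(1) is onto. Conversely, a surjection with finite kernel is a quasi-isometry.
\end{proof}

\begin{thebibliography}{MSSW}

\bibitem[Ago]{Ago} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

\bibitem[AGM]{AGM} I.~Agol, D.~Groves and J.~Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).

\bibitem[AMO]{AMO} G.~Arzhantseva, A.~Minasyan and D.~Osin, \emph{The SQ-universality and residual properties of relatively hyperbolic groups}, J. Algebra 315 (2007).

\bibitem[Bau]{Bau} G.~Baumslag, \emph{On generalised free products}, Math. Z. 78 (1962).

\bibitem[BKMM]{BKMM} J.~Behrstock, B.~Kleiner, Y.~Minsky and L.~Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

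\bibitem[Bis]{Bis} K.~Biswas, \emph{Flows, fixed points and rigidity for Kleinian groups}, Geom. Funct. Anal. 22 (2012).

\bibitem[Cha]{Cha} C.~Champetier, \emph{L'espace des groupes de type fini}, Topology 39 (2000).

\bibitem[Dah]{Dah} F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003).

\bibitem[DGO]{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem[DS]{DS} C.~Dru\c{t}u and M.~Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem[GPS]{GPS} M.~Gromov and I.~Piatetski-Shapiro, \emph{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES 66 (1988).

\bibitem[GM]{GM} D.~Groves and J.~Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

\bibitem[HMM]{HMM} P.~Heim, J.~MacManus and L.~Mineh, \emph{Realising all countable groups as quasi-isometry groups}, arXiv:2601.06261.

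\bibitem[Hru]{Hru} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem[Kap]{Kap} I.~Kapovich, \emph{A non-quasiconvexity embedding theorem for hyperbolic groups}, Math. Proc. Cambridge Philos. Soc. 127 (1999).

\bibitem[KK]{KK} M.~Kapovich and B.~Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).

\bibitem[Mar18]{Mar18} A.~Margolis, \emph{Quasi-isometry invariance of group splittings over coarse Poincar\'e duality groups}, Proc. Lond. Math. Soc. 116 (2018).

\bibitem[MSSW]{MSSW} A.~Margolis, S.~Shepherd, E.~Stark and D.~Woodhouse, \emph{Graphically discrete groups and rigidity}, arXiv:2303.04843.

\bibitem[Mar91]{Mar91} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MPP]{MPP} E.~Mart\'inez-Pedroza and P.~Przytycki, \emph{Dismantlable classifying space for the family of parabolic subgroups of a relatively hyperbolic group}, J. Inst. Math. Jussieu 18 (2019).

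\bibitem[MS]{MS} E.~Mart\'inez-Pedroza and L.~J.~S\'anchez Salda\~na, \emph{Quasi-isometric rigidity of subgroups and filtered ends}, Algebr. Geom. Topol. 22 (2022).

\bibitem[MOW]{MOW} A.~Minasyan, D.~Osin and S.~Witzel, \emph{Quasi-isometric diversity of marked groups}, J. Topol. 14 (2021).

\bibitem[MSW]{MSW} L.~Mosher, M.~Sageev and K.~Whyte, \emph{Quasi-actions on trees II: Finite depth Bass--Serre trees}, Mem. Amer. Math. Soc. 214 (2011).

\bibitem[Ols]{Ols} A.~Yu.~Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).

\bibitem[Osi06]{Osi06} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem[Osi07]{Osi07} D.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem[Osi10]{Osi10} D.~Osin, \emph{Small cancellations over relatively hyperbolic groups and embedding theorems}, Ann. of Math. 172 (2010).

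\bibitem[Osi21]{Osi21} D.~Osin, \emph{A topological zero-one law and elementary equivalence of finitely generated groups}, Ann. Pure Appl. Logic 172 (2021).

\bibitem[PS]{PS} N.~Petrosyan and B.~Sun, \emph{Cohomology of group theoretic Dehn fillings II}, Adv. Math. 437 (2024); arXiv:1908.01290.

\bibitem[Roe]{Roe} J.~Roe, \emph{Lectures on coarse geometry}, Amer. Math. Soc., 2003.

\bibitem[Sch95]{Sch95} R.~Schwartz, \emph{The quasi-isometry classification of rank one lattices}, Publ. Math. IH\'ES 82 (1995).

\bibitem[Sch97]{Sch97} R.~Schwartz, \emph{Symmetric patterns of geodesics and automorphisms of surface groups}, Invent. Math. 128 (1997).

\bibitem[Yan]{Yan} W.~Yang, \emph{Peripheral structures of relatively hyperbolic groups}, J. Reine Angew. Math. 689 (2014).

\end{thebibliography}
\end{document}
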